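\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\CP}{\mathbb P}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\spe}{\operatorname{sp}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\chr}{\operatorname{char}}
\newcommand{\form}{\langle\,,\rangle}

\begin{document}

\title[Parametrizations of hypersurfaces of small slopes]{Degrees of parametrizations of hypersurfaces of small slopes}
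\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every uniruled or unirational parametrization of a very general hypersurface of degree $d$ has degree at least $d!/C^d$, where $C$ is an absolute constant.
This holds in all dimensions and in all characteristics other than two, and for uniruled parametrizations it is optimal up to the value of $C$.
\end{abstract}

\maketitle

\section{Introduction}

A smooth complex hypersurface $X\subset \CP^{N+1}$ of degree $d$ is uniruled if its slope $d/(N+1)$ is at most one, and it is unirational if $N$ is large compared to $d$, see \cite{HMP}.
The rationality problem asks whether $X$ can be parametrized with degree one.
More generally, one may ask how small the degree of a parametrization can be.

By a \emph{parametrization} of a variety $X$ over an algebraically closed field, we mean a dominant rational map
$$
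f:W\times \CP^s\dashrightarrow X ,
$$
where $W$ is a variety with $\dim W<\dim X$.
Its \emph{index} is the greatest common divisor of the degrees of the closed points of the generic fibre, taken in the domain of definition of $f$.
If $f$ is generically finite, then its index is its degree; in this case, $f$ is called uniruled if $s=1$, and unirational if $W$ is a point.
A positive-dimensional variety that is stably rational, retract rational or ruled has a parametrization of index one.

Koll\'ar \cite{kollar} proved that a prime $p$ divides the degree of every uniruled parametrization of a very general complex hypersurface with $d\geq p\lceil \frac{N+3}{p+1}\rceil$; see \cite{fiammengo} for recent refinements of his method.
Building on \cite{voisin,CTP}, Totaro \cite{totaro} proved stable irrationality in a similar range.
These results need slopes larger than $\frac 23$.
Small slopes were reached by Schreieder \cite{Sch-JAMS}, who showed that very general hypersurfaces with $N\geq 3$ and $d\geq \log_2N+2$ are stably irrational in any characteristic other than two.
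After improvements in \cite{NO,moe,LS}, the condition on the dimension was removed by Hotchkiss \cite{hotchkiss} for $d\geq 5$ and by B\"ohning, Graf von Bothmer, Pirutka and Zhang \cite{BBPZ} for $d=4$; see \cite{LX} for characteristic two.

Further lower bounds come from the torsion order, which divides the degree of any unirational parametrization.
Chatzistamatiou and Levine \cite{CL} found prime power divisors of it for large slopes.
Schreieder \cite{Sch-torsion} showed that it is divisible by all integers $m\leq d-\log_2N$ that are invertible in the ground field, see also \cite{LS}.
All of these bounds divide $\operatorname{lcm}(1,\dots ,d)$, and so they grow at most exponentially in $d$.
If $N$ is large compared to $d$, the only divisor that remains is the factor $2$ from \cite{hotchkiss,BBPZ}.

\subsection{Main result}

We prove a lower bound that does not depend on the dimension and that grows like $d!$.
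For a prime $p$, put $e:=\lfloor \frac{d}{p+1}\rfloor$ and
$$
j_p(d):=\begin{cases}
e-\left\lceil \frac{e+2}{p+1}\right\rceil &\text{if $e\geq 3$;}\\
0 &\text{otherwise.}
\end{cases}
$$

\begin{theorem}\label{thm:main}
Let $X\subset \CP^{N+1}_k$ be a very general hypersurface of degree $d$ and arbitrary dimension $N\geq 1$ over an uncountable field $k$ with $\chr(k)\neq 2$.
Then the index of every parametrization of $X_{\overline k}$ is divisible by
$$
M(d):=\prod_{p\neq \chr(k)}p^{j_p(d)} .
$$
\end{theorem}

In characteristic zero, some values of $M(d)$ are as follows.

\medskip
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|c|c|c|}
\hline
$d$ & $9$ & $12$ & $18$ & $24$ & $36$\\ \hline
$M(d)$ & $2$ & $2^2\cdot 3$ & $2^3\cdot 3^2\cdot 5^2$ & $2^4\cdot 3^4\cdot 5^3\cdot 7^2$ & $2^7\cdot 3^6\cdot 5^4\cdot 7^3\cdot 11^2$\\ \hline
\end{tabular}
\end{center}
\medskip

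Since $M(d)>1$ for $d\geq 9$, the theorem contains the stable irrationality results of \cite{Sch-JAMS,hotchkiss} in these degrees, with a different proof.
The exponent $j_p(d)$ is roughly $d/(p+2)$, while the exponent of $p$ in $d!$ is roughly $d/(p-1)$.
This leads to the following.

\begin{corollary}\label{cor:factorial}
There is an absolute constant $C$ such that, for $X$ as in Theorem \ref{thm:main}, every parametrization of $X_{\overline k}$ has index at least $d!/C^d$.
In particular, every unirational parametrization has degree at least $d!/C^d$.
\end{corollary}

\subsection{Sharpness}

If $d\leq N$, then $X$ is covered by lines, and these give an upper bound of the same shape.

\begin{corollary}\label{cor:sharp}
Let $X$ be as in Theorem \ref{thm:main}, with $d\leq N$.
Then the smallest degree $m$ of a uniruled parametrization of $X_{\overline k}$ satisfies
$$
d!/C^d\leq m\leq d! .
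$$
Hence, $\log m=d\log d+O(d)$, uniformly in the dimension and in the ground field.
\end{corollary}

We do not determine $m$ exactly.
If $N$ is large, then $X$ contains a $(d-1)$-plane, and the lines that meet this plane suggest that the optimal divisor in Theorem \ref{thm:main} is $(d-1)!$.
For $d=3$, this would include the stable irrationality of very general cubics of large dimension, which remains open; see \cite{EGFS} for cubic threefolds.
Moreover, our proof uses that a parametrization produces rational curves, and not merely rational equivalences.
It therefore does not show that $M(d)$ divides the torsion order of $X$.

\subsection{Method}

As in \cite{Sch-JAMS}, we degenerate $X$ to a variety with a fibration, and we use a second degeneration to analyse it.
We do not use unramified cohomology.
Our fibres are given by equations of the form
\begin{align}\label{eq:intro}
G(x_1,\dots ,x_e,\ y_0y_1^p,\ y_1y_2^p,\ \dots ,\ y_{n-1}y_n^p)=0 ,
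\end{align}
where $G$ is a very general polynomial of degree $e$, and where $x_1,\dots ,x_j$ and $y_0$ are functions on the base.
This equation has degree $e(p+1)$, however large $n$ is.
The base is a complete intersection of dimension $j+1$ that is not uniruled.
It is cut out by a degeneration of the type introduced by Mori \cite{mori} and used in \cite{kollar,totaro}; a related weighted blow-up appears in \cite{BBPZ}.
Since rational curves specialize to chains of rational curves, a parametrization of $X$ yields a decomposition of a multiple of the diagonal relative to the base, see Section \ref{sec:degeneration}.

The main new step is to show that such a multiple is divisible by $p^j$.
For fixed $y_0$, equation (\ref{eq:intro}) describes a cyclic cover of degree $p^n$ of the smooth hypersurface $V=\{G=0\}$.
We study the action on the cohomology of $V$ of those correspondences that lift to this cover.
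If we restrict such a correspondence to the last coordinate hyperplane, we obtain a correspondence of the same kind on the hyperplane section, plus $p$ times an error term.
This is a congruence in the spirit of Smith theory.
We then move the hyperplane until it is pulled back from the base.
In the limit, the error term is again a correspondence of the same kind, over a base of one dimension less.
Each of the coordinates $x_1,\dots ,x_j$ thus contributes one factor of $p$, see Section \ref{sec:divisibility}.
The actions on cohomology in different dimensions are compared by means of Lefschetz pencils in Section \ref{sec:pencil}.

\section{Preliminaries}

\subsection{Conventions}\label{subsec:conventions}
Varieties are integral.
From now on, $k$ is an uncountable algebraically closed field with $\chr(k)\neq 2$, and $p$ is a prime that is invertible in $k$.
Cohomology means \'etale cohomology, and Tate twists are omitted.
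If $g$ is a function on $V$, then $g$ and $g'$ denote its pullbacks to $V\times V$ via the first and the second projection, respectively.

A complete intersection in a projective space with given coordinates is \emph{very general} if it has defining equations whose coefficients are algebraically independent over the prime field.
This excludes a countable union of proper closed subsets of the parameter space.
A very general hypersurface is smooth, and its intersections with the coordinate hyperplanes are very general as well.

Let $V$ and $V_1$ be very general hypersurfaces of the same degree and dimension over uncountable algebraically closed fields $k$ and $k_1$ of the same characteristic.
Any finite collection of varieties, cycles and rational maps attached to $V$ is defined over a countable algebraically closed subfield of $k$, and this subfield has an embedding into $k_1$ that takes the equation of $V$ to that of $V_1$.
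Degrees, dominance and cohomology do not change under extensions of algebraically closed fields.
In the proofs of Theorems \ref{thm:main} and \ref{thm:divisibility}, we are therefore free to choose the ground field and the very general hypersurface.

\subsection{Specializations}\label{subsec:specialization}
We put $R:=k[[\epsilon]]$ and let $K$ be an algebraic closure of $k((\epsilon))$.
Let $\mathcal X$ be an $R$-scheme of finite type with special fibre $\mathcal X_0$.
A cycle $\Gamma$ on $\mathcal X_K$ specializes to a cycle $\spe(\Gamma)$ of the same dimension on $\mathcal X_0$: one passes to a finite extension of $R$ over which the components of $\Gamma$ are defined, and takes the special fibres of their closures.
This operation commutes with proper pushforward and with restriction to open subschemes.
If $\mathcal X$ is smooth and proper over $R$, then it is compatible with cycle classes in cohomology.
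For any regular function $g$ on $\mathcal X$, we have
\begin{align}\label{eq:sp-commutes}
\spe(\Gamma)\cdot \{g=0\}=\spe(\Gamma\cdot \{g=0\})\ \in \CH_\ast(\mathcal X_0\cap \{g=0\}) .
\end{align}
For these facts, see \cite[Theorem 2.4, \S 20.1 and \S 20.3]{fulton}.

The next lemma is the specialization of $R$-equivalence, due to Koll\'ar \cite{kollar-spec} and Madore \cite{madore}.

\begin{lemma}\label{lem:chain}
Let $A$ be a discrete valuation ring with fraction field $L$ and residue field $l$.
Let $\mathcal X$ be a projective $A$-scheme and let $h:\CP^1_L\to \mathcal X_L$ be an $L$-morphism.
Then there are points $q_0,\dots ,q_r\in \mathcal X(l)$ and $l$-morphisms $h_i:\CP^1_l\to \mathcal X_l$ with $h_i(0)=q_{i-1}$ and $h_i(\infty)=q_i$, such that $q_0$ and $q_r$ are the reductions of $h(0)$ and $h(\infty)$.
\end{lemma}

\begin{proof}
After finitely many blow-ups of closed points of the special fibre, the rational map $\CP^1_A\dashrightarrow \mathcal X$ becomes a morphism, see \cite[Theorem 9.2.7]{liu}.
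It suffices to see that on each of these regular surfaces, any two $l$-points of the special fibre are joined by a chain as in the lemma.
This is clear for $\CP^1_A$.
It is preserved under a blow-up, because nonconstant maps from $\CP^1_l$ lift, and because the fibre of the blow-up over an $l$-point is a point or $\CP^1_l$.
\end{proof}

\subsection{Primitive cohomology}\label{subsec:primitive}
Let $V\subset \CP^{\nu+1}_k$ be a very general hypersurface of degree $e\geq 3$ and dimension $\nu\geq 1$.
Let
$$
T(V)\subset H^\nu(V,\Z_p)
$$
be the kernel of the cup product with the hyperplane class, and let $\form_V$ be the intersection form on $T(V)$.
The module $T(V)$ is free of rank $\frac1e\big((e-1)^{\nu+2}+(-1)^\nu(e-1)\big)\geq 2$, and it is a direct summand of corank at most one in the unimodular lattice $H^\nu(V,\Z_p)$.
The radical of $\form_V$ modulo $p$ thus has dimension at most one, and so
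\begin{align}\label{eq:primitive-form}
\form_V\not\equiv 0 \mod p .
\end{align}

A $\nu$-cycle $\Gamma$ on $V\times V$ defines a bilinear form
$$
b_\Gamma:T(V)\times T(V)\longrightarrow \Z_p,\qquad b_\Gamma(a_1,a_2):=\int_{\Gamma}pr_1^\ast a_1\cup pr_2^\ast a_2 .
$$
For the diagonal, this is $\form_V$.

By a \emph{standard open subset} $V^\ast\subset V$, we mean the complement of some of the coordinate hyperplanes.
By the weak Lefschetz theorem, the elements of $T(V)$ restrict to zero on smooth hyperplane sections.
Hence, $b_\Gamma=0$ if $\Gamma$ is supported on the complement of $V^\ast\times V^\ast$.
By the localization sequence, $b_\Gamma$ is therefore well defined for
$$
\Gamma\in \CH_\nu(V^\ast\times V^\ast),
$$
and it does not change if we shrink $V^\ast$ to a smaller standard open subset.
If $\Gamma$ is a $\nu$-cycle on a scheme that is finite over $V^\ast\times V^\ast$, then $b_\Gamma$ denotes the form of its pushforward.

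\subsection{Complete intersections that are not Fano}
In characteristic zero, the following statements are consequences of the existence of a nonzero regular differential form of top degree.
In positive characteristic, item (\ref{item:katz}) is due to Katz \cite[Expos\'e XXI]{SGA7}, and item (\ref{item:RW}) is proved by Riedl and Woolf \cite{RW}.

\begin{theorem}\label{thm:nonFano}
Let $B\subset \CP^r_k$ be a very general complete intersection of positive dimension whose degrees add up to at least $r+1$.
Then:
\begin{enumerate}
\item the primitive part of $H^{\dim B}(B,\Q_p)$ is not supported on a divisor;\label{item:katz}
\item $B$ is not uniruled.\label{item:RW}
\end{enumerate}
\end{theorem}

\section{Degeneration method}\label{sec:degeneration}

Let $Y\to S$ be a dominant morphism of varieties over $k$.
For a dense open subset $U\subset Y$, the diagonal defines a rational point $\delta$ of the $k(Y)$-scheme $U\times_S\Spec k(Y)$.
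We say that $Y\to S$ is \emph{$p^j$-obstructed} if, for every such $U$, any integer $m$ with
$$
m\cdot \delta=0\in \CH_0(U\times_S\Spec k(Y))
$$
is divisible by $p^j$.
This is a property of the generic fibre of $Y\to S$.
The following proposition turns it into a statement over an algebraically closed field.

\begin{proposition}\label{prop:degeneration}
Let $Y\to S$ be $p^j$-obstructed.
Let $B$ be a variety that is not uniruled, and let $B\to S$ be a finite, surjective and generically \'etale morphism of degree prime to $p$.
Let $\mathcal X$ be a flat affine $R$-scheme of finite type, such that $X:=\mathcal X_K$ is integral and $\mathcal X_0\simeq Y\times_SB$.
Then the index of every parametrization of $X$ is divisible by $p^j$.
\end{proposition}

\begin{proof}
Put $N:=\dim X=\dim Y$, and let $\overline{\mathcal X}$ be the closure of $\mathcal X$ in some projective space over $R$.
Let $f:W\times \CP^s\dashrightarrow X$ be a parametrization over $K$.
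Consider a closed point of the generic fibre, with residue field $L$, and put $m:=[L:K(X)]$.
We have to show that $p^j$ divides $m$.

The chosen point is a pair $(w,a)\in W(L)\times \CP^s(L)$.
The map $f$ is defined on a nonempty open subset of $\{w\}\times \CP^s_L$, and hence at $(w,a_0)$ for some $a_0\in \CP^s(K)$.
Since $\dim W<N$, the point $f(w,a_0)$ lies on a proper closed subset of $X$.
The line through $a$ and $a_0$ thus gives a morphism $h:\CP^1_L\to \overline{\mathcal X}$, such that $h(0)$ is the generic point of $X$, while $h(\infty)$ lies on a closed subset $D\subset \overline{\mathcal X}_K$ of dimension less than $N$.

These data descend to a finite extension of $k((\epsilon))$.
After replacing $R$ by its integral closure in that extension, we may assume that $L$ is an extension of degree $m$ of the function field of $\mathcal X$, and that $D$ is a closed subset of the generic fibre of $\overline{\mathcal X}$.
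The closure $\overline D\subset \overline{\mathcal X}$ meets the special fibre in dimension less than $N$.
Hence, there is a dense open subset $U\subset Y$ such that the open subset
$$
U':=U\times_SB\subset \overline{\mathcal X}_0
$$
is disjoint from $\overline D$.

The generic fibre of $Y\times_SB\to Y$ is \'etale of degree prime to $p$.
It therefore contains a point $\eta$ such that $[\kappa(\eta):k(Y)]$ is prime to $p$.
Since $\mathcal X_0$ is reduced at $\eta$, the local ring $\mathcal O_{\mathcal X,\eta}$ is an excellent discrete valuation ring.
Consequently,
$$
m=\sum_A e_A\cdot [l_A:\kappa(\eta)] ,
$$
where $A$ runs through the discrete valuation rings of $L$ above $\mathcal O_{\mathcal X,\eta}$, with ramification indices $e_A$ and residue fields $l_A$.
Fix one such $A$ and put $l:=l_A$.
It suffices to prove that $p^j$ divides $[l:k(Y)]$.

Lemma \ref{lem:chain}, applied to $\overline{\mathcal X}_A$, gives a chain of morphisms $h_i:\CP^1_l\to \overline{\mathcal X}_0\times_kl$ that joins points $q_0,\dots ,q_r$.
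Here $q_0\in U'(l)$ lies over $\eta$, while $q_r$ lies on $\overline D$.
After shortening the chain, we may assume that $q_0,\dots ,q_{r-1}\in U'(l)$ and $q_r\notin U'(l)$.
Put $C_i:=h_i^{-1}(U'_l)$, and let $b\in B(l)$ be the image of $q_0$.

The point $b$ lies over the generic point of $B$.
Since $B$ is not uniruled, every rational map $\CP^1_l\dashrightarrow B_l$ that passes through $b$ is constant, see \cite[IV.1.3]{kollar-book}.
By induction on $i$, each $C_i$ thus maps into the fibre of $U'_l\to B_l$ over $b$.
This fibre is $U\times_S\Spec l$, and $C_i$ is proper over it.
We conclude that
$$
[q_0]=[q_1]=\dots =[q_{r-1}]=0\in \CH_0(U\times_S\Spec l) ,
$$
where the last equality holds because $\infty\notin C_r$.
The pushforward of $[q_0]$ to $U\times_S\Spec k(Y)$ is $[l:k(Y)]\cdot \delta$.
Since $Y\to S$ is $p^j$-obstructed, $p^j$ divides $[l:k(Y)]$.
\end{proof}

\section{Correspondences in a Lefschetz pencil}\label{sec:pencil}

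In this section we show that a correspondence which preserves a pencil of hyperplane sections acts by one and the same scalar on the hypersurface and on the members of the pencil.

\begin{proposition}\label{prop:pencil}
Let $V\subset \CP^{\nu+1}_k$ be a very general hypersurface of degree $e\geq 3$ and dimension $\nu\geq 2$.
Let $x$ be one of the coordinates on a standard affine chart $\A^{\nu+1}\subset \CP^{\nu+1}$, and let $Z\subset V$ be the hyperplane section $\{x=0\}$.
Let $V^\ast\subset V\cap \A^{\nu+1}$ be a standard open subset such that $Z^\ast:=Z\cap V^\ast$ is nonempty.
Let $\Gamma$ be a $\nu$-cycle on $\{x=x'\}\subset V^\ast\times V^\ast$, and put
$$
\Gamma_Z:=\Gamma\cdot \{x=0\}\in \CH_{\nu-1}(Z^\ast\times Z^\ast) .
$$
Then there is some $\mu\in \Z_p$ with
$$
b_\Gamma=\mu\cdot \form_V\qquad \text{and}\qquad b_{\Gamma_Z}=\mu\cdot \form_Z .
$$
In particular, $b_\Gamma$ is divisible by $p^j$ if and only if $b_{\Gamma_Z}$ is.
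\end{proposition}

\begin{proof}
A very general hypersurface has a point with nondegenerate second fundamental form.
As $\chr(k)\neq 2$, a general pencil of hyperplanes is therefore a Lefschetz pencil on it, see \cite[Expos\'e XVII, \S 3]{SGA7}.
All pencils of hyperplanes are projectively equivalent.
Since $V$ is very general, it follows that $x$ defines a Lefschetz pencil $\pi:\widetilde V\to \CP^1$, where $\widetilde V$ is the blow-up of $V$ along the base locus.
Its fibre over $0$ is $Z$.

We use the following standard facts, see \cite[\S 5]{weil1} and \cite[\S 4.3]{weil2}.
Let $\iota$ be the inclusion into $\CP^1$ of the open subset over which $\pi$ is smooth.
The vanishing cycles span a local system $\mathcal T$ on this subset, with stalk $T(Z)\otimes \Q_p$ at $0$.
It is absolutely irreducible, and its rank is at least two by Section \ref{subsec:primitive}.
In particular, the vanishing cycles are nonzero.
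The sheaves $R^i\pi_\ast \Q_p$ are therefore constant for $i\neq \nu-1$, and $R^{\nu-1}\pi_\ast \Q_p$ is the direct sum of $\iota_\ast \mathcal T$ and a constant sheaf.

Let $\widetilde \Gamma$ be the closure of $\Gamma$ in $\widetilde V\times_{\CP^1}\widetilde V$.
Since $\widetilde V$ is smooth and $\pi$ is proper, its cycle class is an element
$$
\gamma\in H^{BM}_{2\nu}(\widetilde V\times_{\CP^1}\widetilde V,\Q_p)\simeq \End(R\pi_\ast \Q_p) ,
$$
see e.g.\ \cite[\S 2]{CH}.
This endomorphism acts on $H^\ast(\widetilde V,\Q_p)$ by the correspondence $\widetilde\Gamma$.
On the stalk $H^\ast(Z,\Q_p)$, it acts by the restriction of $\widetilde \Gamma$ to $Z\times Z$, which is a class that extends $\Gamma_Z$.
By Schur's lemma, $\gamma$ preserves $\iota_\ast \mathcal T$ and acts on it by a scalar $\mu\in \Q_p$.
This proves $b_{\Gamma_Z}=\mu\cdot \form_Z$.

Let $L^\bullet$ be the Leray filtration on $H^\ast(\widetilde V,\Q_p)$.
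Constant sheaves on $\CP^1$ have no cohomology in degree one, and so $\gamma$ acts by $\mu$ on
$$
L^1H^\nu/L^2H^\nu\simeq H^1(\CP^1,\iota_\ast \mathcal T) .
$$
Let $a_1,a_2\in T(V)$, viewed as classes on $\widetilde V$.
They vanish on the smooth fibres of $\pi$, and $R^\nu\pi_\ast \Q_p$ is constant, so they lie in $L^1$.
Hence, $(\gamma-\mu)a_2\in L^2$, and
$$
a_1\cup (\gamma-\mu)a_2\in L^3=0 .
$$
This proves $b_\Gamma=\mu\cdot \form_V$.
The integrality of $\mu$ and the last assertion follow from (\ref{eq:primitive-form}), applied to $V$ and to $Z$.
\end{proof}

\section{A divisibility result}\label{sec:divisibility}

Fix integers $e\geq 3$, $n\geq 0$ and $0\leq j\leq e$.
Let
$$
G\in k[x_1,\dots ,x_e,u_1,\dots ,u_n]
$$
be a polynomial of degree $e$ whose coefficients are algebraically independent over the prime field.
It defines a very general hypersurface $V\subset \CP^{e+n}_k$ of dimension $\nu:=e+n-1$.
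We put
$$
V^\circ:=V\cap (\A^e\times \Gm^n) .
$$
Let $Q_j(V)\subset V^\circ\times V^\circ\times \Gm^n$ be the closed subscheme given by
\begin{align}\label{eq:Q}
x_i'=x_i\quad (1\leq i\leq j)\qquad \text{and}\qquad u_i'=\theta_{i-1}\theta_i^p\cdot u_i\quad (1\leq i\leq n),
\end{align}
where $\theta_1,\dots ,\theta_n$ are the coordinates on the last factor, and where $\theta_0:=1$.
This scheme is finite over $V^\circ\times V^\circ$, and so any $\nu$-cycle $\Theta$ on it defines a bilinear form $b_\Theta$ on $T(V)$.

\begin{theorem}\label{thm:divisibility}
Let $\Theta\subset Q_j(V)$ be a closed subvariety of dimension $\nu$.
If one of the two projections $\Theta\to V$ is not dominant, then $b_\Theta$ is divisible by $p^j$.
\end{theorem}

\begin{proof}
The involution $(v,v',\theta)\mapsto (v',v,\theta^{-1})$ of $Q_j(V)$ transposes $b_\Theta$, up to a sign.
We may thus assume that the first projection is not dominant.
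Let $D\subsetneq V$ be the closure of its image.
There is nothing to prove for $j=0$, and so we assume $j\geq 1$.
We argue by induction on $n$, for all $j$ and all ground fields at once.

\medskip
\textbf{Step 1.} The case $n=0$.

Here, $Q_j(V)$ is contained in $\{x_j=x_j'\}\subset V^\circ\times V^\circ$.
We apply Proposition \ref{prop:pencil} to the hyperplane section $Z=\{x_j=0\}$, which is a very general hypersurface of degree $e$ in $\CP^{e-1}$.
If $x_j$ vanishes on $\Theta$, then $\Theta_Z=0$.
Otherwise, $D\cap Z\neq Z$, and $\Theta_Z$ is supported on $(D\cap Z)\times Z$.
In both cases, the identity $b_{\Theta_Z}=\mu\cdot \form_Z$ shows that $\mu\cdot T(Z)\otimes \Q_p$ is supported on a divisor.
Hence, $\mu=0$ by Theorem \ref{thm:nonFano}, and so $b_\Theta=0$.

\medskip
From now on, $n\geq 1$.

\medskip
\textbf{Step 2.} Choice of a degeneration.

Let $V_0\subset \CP^{e+n}_k$ be a very general hypersurface of degree $e$, with affine coordinates
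$$
x_1,\dots ,x_e,\ u_1,\dots ,u_{n-1},\ \xi .
$$
Over $K$, we replace the coordinate $\xi$ by
$$
u_n:=x_j+\epsilon \xi .
$$
This changes the coefficients of the equation by an invertible linear map whose entries are rational functions in $\epsilon$ over the prime field.
Hence, $(V_0)_K$ is very general in the new coordinates.
By Section \ref{subsec:conventions}, we may assume that $V=(V_0)_K$, and that $\Theta$ is defined over $K$.

The equation $u_n=0$ defines a smooth family of hyperplane sections over $R$, with geometric generic fibre and special fibre
$$
Z:=V\cap \{u_n=0\}\qquad \text{and}\qquad Z_0:=V_0\cap \{x_j=0\} .
$$
Both are very general hypersurfaces of the kind considered in the theorem, with $n-1$ in place of $n$.
On $Z$ we use the coordinates $x_1,\dots ,x_e,u_1,\dots ,u_{n-1}$; on $Z_0$ we use the same coordinates, except that $\xi$ takes the place of $x_j$.

Let $V_0^\ast\subset V_0\cap \A^{e+n}$ be the open subset where $u_1\cdots u_{n-1}\neq 0$.
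Let
$$
P\subset V_0^\ast\times V_0^\ast\times \Gm^{n-1}
$$
be defined by all equations in (\ref{eq:Q}), except the one for $u_n'$.
This is a $k$-scheme, finite over $V_0^\ast\times V_0^\ast$, and we have
\begin{align}\label{eq:P}
P_K\cap \{u_n=u_n'=0\}=Q_j(Z)\qquad \text{and}\qquad P\cap \{x_j=0\}=Q_{j-1}(Z_0) .
\end{align}
The second equality holds because $x_j'=x_j$ on $P$.

\medskip
\textbf{Step 3.} Restriction to $Z$.

Forgetting $\theta_n$ gives a quasi-finite morphism $\Theta\to P_K$.
Let $\tau:\widetilde \Theta\to P_K$ be the normalization of the closure of its image in the function field of $\Theta$, and put $\Gamma:=\tau_\ast [\widetilde \Theta]$.
Then $b_\Gamma=b_\Theta$.

On $\widetilde \Theta$, the functions $u_n$ and $u_n'$ are regular and nonzero, $\theta_{n-1}$ is a unit, and $\theta_n$ is a rational function with
$$
u_n'=\theta_{n-1}\theta_n^p\cdot u_n .
$$
If $E\subset \widetilde \Theta$ is a prime divisor along which $u_n'$ does not vanish, then this identity shows that $\ord_E(u_n)$ is divisible by $p$.
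Pushing forward the divisor of $u_n$ and using (\ref{eq:P}), we obtain an equality of cycles
\begin{align}\label{eq:smith}
\Gamma\cdot \{u_n=0\}=\Phi+p\cdot \Psi ,
\end{align}
where $\Phi$ is a $(\nu-1)$-cycle on $Q_j(Z)$, and $\Psi$ is a $(\nu-1)$-cycle on $P_K\cap \{u_n=0\}$.

The first projection maps the supports of $\Phi$ and $\Psi$ into $D\cap Z$.
Since $D$ is irreducible and not contained in $Z$, we have
\begin{align}\label{eq:dimension}
\dim (D\cap Z)\leq \nu-2<\dim Z .
\end{align}
The induction hypothesis therefore applies to each component of $\Phi$, and gives
\begin{align}\label{eq:Phi}
b_\Phi\equiv 0\mod p^j .
\end{align}

\medskip
\textbf{Step 4.} Specialization to $Z_0$.

We specialize (\ref{eq:smith}) in the $R$-scheme $P_R$.
Since $u_n$ reduces to $x_j$, (\ref{eq:sp-commutes}) and (\ref{eq:P}) yield
\begin{align}\label{eq:limit}
\spe(\Gamma)\cdot \{x_j=0\}=\spe(\Phi)+p\cdot \spe(\Psi)\ \in \CH_{\nu-1}(Q_{j-1}(Z_0)) .
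\end{align}
Under the isomorphism $T(Z)\simeq T(Z_0)$ given by smooth and proper base change, $b_\Phi$ corresponds to $b_{\spe(\Phi)}$.
The latter is thus divisible by $p^j$, by (\ref{eq:Phi}).

The first projection maps the support of $\spe(\Psi)$ into the specialization of $D\cap Z$, which is a proper closed subset of $Z_0$ by (\ref{eq:dimension}).
Hence, the induction hypothesis applies to each component of $\spe(\Psi)$, now with $j-1$ in place of $j$.
It shows that $b_{\spe(\Psi)}$ is divisible by $p^{j-1}$.

Altogether, the form on $T(Z_0)$ that is defined by the class (\ref{eq:limit}) is divisible by $p^j$.
The pushforward of $\spe(\Gamma)$ to $V_0^\ast\times V_0^\ast$ is supported on $\{x_j=x_j'\}$.
By Proposition \ref{prop:pencil}, $b_{\spe(\Gamma)}$ is therefore divisible by $p^j$ as well.
Under $T(V)\simeq T(V_0)$, this form corresponds to $b_\Gamma=b_\Theta$, and the theorem follows.
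\end{proof}

We now consider the variety from the introduction:
\begin{align}\label{eq:Y}
Y:=\{G(x_1,\dots ,x_e,y_0y_1^p,\dots ,y_{n-1}y_n^p)=0\}\subset \A^e\times \Gm^{n+1} .
\end{align}
Putting $u_i=y_{i-1}y_i^p$, and using $y_n$ as the last coordinate, we get an isomorphism $Y\simeq V^\circ\times \Gm$.
In particular, $Y$ is a smooth variety of dimension $e+n$.
Let $S:=\A^j\times \Gm$, and let $Y\to S$ be given by $(x_1,\dots ,x_j,y_0)$.
For $j<e$, this morphism is dominant, because we can solve the equation of $Y$ for $x_e$.

\begin{corollary}\label{cor:obstructed}
If $j<e$, then $Y\to S$ is $p^j$-obstructed.
\end{corollary}

\begin{proof}
Suppose that $m\cdot \delta=0\in \CH_0(U\times_S\Spec k(Y))$ for some dense open subset $U\subset Y$.
By spreading out and by the localization sequence,
\begin{align}\label{eq:decomposition}
m\cdot \Delta_Y=\Gamma_1+\Gamma_2\ \in \CH_{\nu+1}(Y\times_SY) ,
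\end{align}
where $\Gamma_1$ and $\Gamma_2$ are supported on $D\times_SY$ and $Y\times_SD$, respectively, for some closed subset $D\subsetneq Y$.

The functions $\theta_i:=y_i'/y_i$ define a morphism
$$
\rho:Y\times_SY\longrightarrow Q_j(V) .
$$
Each of the two functions $y_n$ and $y_n'$ identifies $\rho$ with the projection $Q_j(V)\times \Gm\to Q_j(V)$.
Hence, $\rho^\ast$ is an isomorphism on Chow groups.
For any $\lambda\in k^\ast$, its inverse is given by intersection with $\{y_n=\lambda\}$, and also by intersection with $\{y_n'=\lambda\}$.

Choose $\lambda$ such that $D\subset V^\circ\times \Gm$ does not contain $V^\circ\times \{\lambda\}$.
We intersect $\Delta_Y$ and $\Gamma_1$ with $\{y_n=\lambda\}$, and $\Gamma_2$ with $\{y_n'=\lambda\}$.
Then (\ref{eq:decomposition}) becomes
$$
m\cdot (\Delta_{V^\circ}\times \{1\})=\Theta_1+\Theta_2\ \in \CH_\nu(Q_j(V)) ,
$$
where no component of $\Theta_i$ dominates $V$ via the $i$-th projection.
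By Theorem \ref{thm:divisibility}, the form $m\cdot \form_V=b_{\Theta_1}+b_{\Theta_2}$ is divisible by $p^j$.
By (\ref{eq:primitive-form}), $p^j$ divides $m$.
\end{proof}

\section{Proof of main results}

\subsection{Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $k$ is algebraically closed.
Let $p\neq \chr(k)$ be a prime with $e:=\lfloor \frac{d}{p+1}\rfloor\geq 3$, and put
$$
c:=\left\lceil \frac{e+2}{p+1}\right\rceil\qquad \text{and}\qquad j:=j_p(d)=e-c .
$$
Then $1\leq j<e$.
We have to show that $p^j$ divides the index of every parametrization of $X$.

If $N<e$, then $d\geq 3e\geq N+2$.
By Theorem \ref{thm:nonFano}, $X$ is then not uniruled, and so it has no parametrization at all.
We may thus assume that $n:=N-e\geq 0$.

We use the coordinates
$$
x_1,\dots ,x_j,\ y_0,\dots ,y_n,\ z_1,\dots ,z_c
$$
on $\A^{N+1}$, and we choose the following polynomials over $k$, in such a way that all of their coefficients together are algebraically independent over the prime field:
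\begin{itemize}
\item a polynomial $G$ of degree $e$, as in Section \ref{sec:divisibility};
\item polynomials $f_1,\dots ,f_c$ of degree $p+1$ in $x_1,\dots ,x_j,y_0,z_1,\dots ,z_c$;
\item a polynomial $H$ of degree $d$ in the coordinates of $\A^{N+1}$.
\end{itemize}
Let $Y\to S=\A^j\times \Gm$ be as in (\ref{eq:Y}).
By Corollary \ref{cor:obstructed}, this morphism is $p^j$-obstructed.

Let
$$
B:=\{f_1=\dots =f_c=0\}\subset S\times \A^c .
$$
This is an open subset of a very general complete intersection of $c$ hypersurfaces of degree $p+1$ in $\CP^{e+1}$.
Since $c(p+1)\geq e+2$, it is not uniruled, by Theorem \ref{thm:nonFano}.
The morphism $B\to S$ is the restriction of a general linear projection.
It is therefore finite, surjective and generically \'etale of degree $(p+1)^c$, which is prime to $p$.

With additional coordinates $x_{j+1},\dots ,x_e$, we define an affine $R$-scheme
$$
\mathcal X\subset (\A^e\times \Gm^{n+1}\times \A^c)_R
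$$
by the $c+1$ equations
\begin{align*}
f_i-\epsilon\, x_{j+i}&=0\qquad (1\leq i\leq c),\\
G(x_1,\dots ,x_e,y_0y_1^p,\dots ,y_{n-1}y_n^p)+\epsilon H&=0 .
\end{align*}
Its special fibre is $Y\times_SB$.
This is finite over $Y$, and so it has the expected dimension $N$.
Hence, $\mathcal X$ is flat over $R$.

Over $K$, we can eliminate $x_{j+1},\dots ,x_e$.
This identifies $\mathcal X_K$ with an open subset of the hypersurface in $\CP^{N+1}_K$ with affine equation
$$
G\left(x_1,\dots ,x_j,\ \frac{f_1}{\epsilon},\dots ,\frac{f_c}{\epsilon},\ y_0y_1^p,\dots ,y_{n-1}y_n^p\right)+\epsilon H=0 .
$$
The first summand has degree at most $e(p+1)\leq d$.
The coefficients of $H$ are algebraically independent over the field generated by $\epsilon$ and by the coefficients of $G,f_1,\dots ,f_c$.
The above hypersurface is therefore very general of degree $d$, and by Section \ref{subsec:conventions}, we may assume that it is $X$.
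Proposition \ref{prop:degeneration} now shows that $p^j$ divides the index of every parametrization of $X$.
\end{proof}

\subsection{Corollaries \ref{cor:factorial} and \ref{cor:sharp}}

\begin{proof}[Proof of Corollary \ref{cor:factorial}]
By Theorem \ref{thm:main}, it suffices to show that $M(d)\geq d!/C^d$.
Let $p\leq d$ be a prime and put $e=\lfloor \frac d{p+1}\rfloor$, so that $e\geq \frac{d-p}{p+1}$.
If $e\geq 3$, then
$$
j_p(d)\geq e-\frac{e+p+2}{p+1}\geq \frac{p(d-p)}{(p+1)^2}-\frac{p+2}{p+1}>\frac{pd}{(p+1)^2}-2 .
$$
If $e\leq 2$, then $pd/(p+1)^2<3$.
The exponent $v_p(d!)$ of $p$ in $d!$ is at most $d/(p-1)$, and so we have in both cases
$$
v_p(d!)-j_p(d)\leq d\cdot \frac{3p+1}{(p-1)(p+1)^2}+3 .
$$
The sum
$$
\sigma:=\sum_p\frac{(3p+1)\log p}{(p-1)(p+1)^2}
$$
over all primes converges, and $\prod_{p\leq d}p\leq 4^d$.
If $\chr(k)=q>0$, then the $q$-part of $d!$ is at most $q^{d/(d\cdot 0+q-1)}\leq 2^d$.
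Altogether,
$$
d!/M(d)\leq \big(2\cdot 4^3\cdot \exp(\sigma)\big)^d ,
$$
which proves the corollary.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sharp}]
The lower bound is Corollary \ref{cor:factorial}.
The upper bound is classical, and we recall the argument.
We may assume that $k$ is algebraically closed.
The lines in $X$ through a general point form a smooth complete intersection of multidegree $(1,2,\dots ,d)$ in $\CP^N$.
Fix a general linear subspace $\Lambda\subset \CP^{N+1}$ of codimension $N-d+1$.
Then the lines in $X$ that pass through a general point and meet $\Lambda$ form a finite scheme of length $d!$.
Let $W$ be a component of the variety of lines in $X$ meeting $\Lambda$, such that the corresponding lines cover $X$.
The universal line over $W$ is birational to $W\times \CP^1$, and it maps to $X$ generically finitely, with degree at most $d!$.
\end{proof}

\begin{thebibliography}{EGFS25}

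\bibitem[BBPZ26]{BBPZ}
C.\ B\"ohning, H.-C.\ Graf von Bothmer, A.\ Pirutka and Z.\ Zhang, \emph{Stable irrationality of quartic hypersurfaces}, arXiv:2611.15702.

\bibitem[CL17]{CL}
A.\ Chatzistamatiou and M.\ Levine, \emph{Torsion orders of complete intersections}, Algebra Number Theory \textbf{11} (2017), 1779--1835.

\bibitem[CTP16]{CTP}
J.-L.\ Colliot-Th\'el\`ene and A.\ Pirutka, \emph{Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable}, Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ \textbf{49} (2016), 371--397.

\bibitem[CH00]{CH}
A.\ Corti and M.\ Hanamura, \emph{Motivic decomposition and intersection Chow groups, I}, Duke Math.\ J.\ \textbf{103} (2000), 459--522.

\bibitem[Del74]{weil1}
P.\ Deligne, \emph{La conjecture de Weil, I}, Publ.\ Math.\ IH\'ES \textbf{43} (1974), 273--307.

\bibitem[Del80]{weil2}
P.\ Deligne, \emph{La conjecture de Weil, II}, Publ.\ Math.\ IH\'ES \textbf{52} (1980), 137--252.

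\bibitem[DK73]{SGA7}
P.\ Deligne and N.\ Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7 II)}, Lecture Notes in Math.\ \textbf{340}, Springer, 1973.

\bibitem[EGFS25]{EGFS}
P.\ Engel, O.\ de Gaay Fortman and S.\ Schreieder, \emph{Matroids and the integral Hodge conjecture for abelian varieties}, arXiv:2507.15704.

\bibitem[Fia26]{fiammengo}
E.\ Fiammengo, \emph{Hypersurfaces that are far from ruled}, arXiv:2611.22972.

\bibitem[Ful98]{fulton}
W.\ Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[HMP98]{HMP}
J.\ Harris, B.\ Mazur and R.\ Pandharipande, \emph{Hypersurfaces of low degree}, Duke Math.\ J.\ \textbf{95} (1998), 125--160.

\bibitem[Hot26]{hotchkiss}
J.\ Hotchkiss, \emph{The rationality problem for hypersurfaces of degree at least five}, arXiv:2610.10509.

\bibitem[Kol95]{kollar}
J.\ Koll\'ar, \emph{Nonrational hypersurfaces}, J.\ Amer.\ Math.\ Soc.\ \textbf{8} (1995), 241--249.

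\bibitem[Kol96]{kollar-book}
J.\ Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[Kol04]{kollar-spec}
J.\ Koll\'ar, \emph{Specialization of zero cycles}, Publ.\ Res.\ Inst.\ Math.\ Sci.\ \textbf{40} (2004), 689--708.

\bibitem[LS25]{LS}
J.\ Lange and S.\ Schreieder, \emph{On the rationality problem for low degree hypersurfaces}, Forum Math.\ Pi \textbf{13} (2025), e25.

\bibitem[LX26]{LX}
J.\ Liang and S.\ Xu, \emph{Decompositions of the diagonal of complete intersections in products of projective spaces}, arXiv:2611.18966.

\bibitem[Liu02]{liu}
Q.\ Liu, \emph{Algebraic geometry and arithmetic curves}, Oxford University Press, 2002.

\bibitem[Mad]{madore}
D.\ Madore, \emph{Sur la sp\'ecialisation de la R-\'equivalence}, preprint.

\bibitem[Moe23]{moe}
S.\ W.\ Moe, \emph{On stable rationality of polytopes}, arXiv:2311.01144.

\bibitem[Mor75]{mori}
S.\ Mori, \emph{On a generalization of complete intersections}, J.\ Math.\ Kyoto Univ.\ \textbf{15} (1975), 619--646.

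\bibitem[NO22]{NO}
J.\ Nicaise and J.\ C.\ Ottem, \emph{Tropical degenerations and stable rationality}, Duke Math.\ J.\ \textbf{171} (2022), 3023--3075.

\bibitem[RW18]{RW}
E.\ Riedl and M.\ Woolf, \emph{Rational curves on complete intersections in positive characteristic}, J.\ Algebra \textbf{494} (2018), 28--39.

\bibitem[Sch19]{Sch-JAMS}
S.\ Schreieder, \emph{Stably irrational hypersurfaces of small slopes}, J.\ Amer.\ Math.\ Soc.\ \textbf{32} (2019), 1171--1199.

\bibitem[Sch21]{Sch-torsion}
S.\ Schreieder, \emph{Torsion orders of Fano hypersurfaces}, Algebra Number Theory \textbf{15} (2021), 241--270.

\bibitem[Tot16]{totaro}
B.\ Totaro, \emph{Hypersurfaces that are not stably rational}, J.\ Amer.\ Math.\ Soc.\ \textbf{29} (2016), 883--891.

\bibitem[Voi15]{voisin}
C.\ Voisin, \emph{Unirational threefolds with no universal codimension 2 cycle}, Invent.\ Math.\ \textbf{201} (2015), 207--237.

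\end{thebibliography}

\end{document}
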